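\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bl}{\mathrm{Bl}\,}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\emb}[2]{\mathrm{Emb}(\R^{#2},\R^{#1})}
\newcommand{\femb}[2]{\overline{\mathrm{Emb}}(\R^{#2},\R^{#1})}
\newcommand{\pair}[2]{\langle #1,\,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Planar graphs and configuration space integral for long knots of codimension two}
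\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$. We show that $\pi_q\emb{n}{n-2}\otimes\Q$ is infinite dimensional whenever $k(n-3)\le q\le k(n-2)$ for some $k\ge1$. This covers all but finitely many degrees, and every positive degree if $n=4$. The classes are iterated satellites of families of diffeomorphisms of a solid torus. They are detected by configuration space integrals associated with planar graphs, which have arbitrarily many loops and need not be trivalent.
\end{abstract}
\maketitle

\section{Introduction}

Let $\emb{n}{j}$ be the space of smooth embeddings $\R^j\to\R^n$ that are standard outside a disk, and let $\femb{n}{j}$ be the homotopy fiber of its inclusion into the corresponding space of immersions. Homotopy groups are based at the standard embedding. This paper concerns the case $n-j=2$.

Sakai and Watanabe \cite{SW} used 1-loop graphs to find nontrivial cohomology classes of degree $(n-j-2)k$ on these spaces, under conditions on $n,j,k$. For $n-j\ge3$ the rational homotopy groups of $\femb{n}{j}$ have since been identified with hairy graph homology \cite{AT,FTW}. In codimension two there is no such identification, and the classes of \cite{SW} have degree zero.

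Several results show that $\pi_q\emb{n}{n-2}\otimes\Q$ can be infinite dimensional. The case $q=n-3$ is due to Budney--Gabai \cite{BG} and Watanabe \cite{W1}, and the case $q=2(n-3)$ to Yoshioka \cite{Y}. Irikura \cite{I} recently obtained infinitely many degrees for odd $n\ge5$. He uses uni-trivalent graphs, whose degrees are multiples of $n-3$. By other methods, Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{FM} obtained $q=n-4$ for odd $n\ge7$, and proved that the groups vanish for $0<q<n-3$ when $n\ge6$ is even.

We will prove the following.

\begin{Thm}[Theorems \ref{thm:Z}, \ref{thm:nontrivial} and \S\ref{ss:end}]\label{thm:main}
Let $n\ge4$, $k\ge1$ and
\[ k(n-3)\le q\le k(n-2). \]
Then $\pi_q\emb{n}{n-2}\otimes\Q$ is infinite dimensional. So are $\pi_q\femb{n}{n-2}\otimes\Q$, $\pi_qB\Diff_\partial(S^1\times D^{n-1})\otimes\Q$, and the $q$-th rational homology of the unknot component of $\emb{n}{n-2}$.
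\end{Thm}

The intervals for $k$ and $k+1$ leave no gap when $k\ge n-4$. Hence:

\begin{Cor}
For $n\ge4$, the space $\pi_q\emb{n}{n-2}\otimes\Q$ is infinite dimensional for all positive $q\ge(n-3)(n-4)$. In particular this holds for all $q\ge1$ if $n=4$, and for all $q\ge2$ if $n=5$.
\end{Cor}

The range in Theorem \ref{thm:main} is the one suggested by graph homology. In codimension two, a hairy graph with $g$ loops, $h$ hairs and $v$ internal vertices has degree $(g-1)(n-3)+(2g+h-2-v)$. For even $n$ and $g\ge1$, the homology is concentrated in $g+h-1\le v\le 2g+h-2$ \cite[Theorem 1.6]{CGP}, which is our interval with $k=g-1$. Thus for even $n$ the theorem covers \emph{every} positive degree in which hairy graph homology can be nonzero. For odd $n$, the bound in \cite{BW} allows one more degree at the top of each interval. We do not decide the $(n-3)(n-4)/2$ positive degrees outside our range, and by \cite{FM} the converse of the theorem fails for odd $n\ge7$.

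We work with families of knot complements, as in \cite{BG,W1}. Our integrals are a variant of Kontsevich's \cite{K2}, with equivariant propagators as in \cite{L,W1} and a separate propagator for each edge as in \cite{KT}. The first cycle is Watanabe's theta surgery \cite{W1,W2}. The following ingredients take us to the whole range.
\begin{enumerate}
\item We use planar graphs with prescribed winding numbers around their faces. No cycle of such a graph can collapse, so there are no hidden faces and no anomaly. Planarity also supplies explicit cocycles for both parities of $n$ (\S\ref{sec:graph}, \S\ref{sec:int}).
\item We apply two operations to families of solid tori: rotation, of degree $1$, and a satellite operation, of degree $n-3$. The latter combines splicing (compare \cite{Bu}) with the resolution of a double point \cite{CCL}. We compute the effect of both on the integrals (\S\ref{sec:nontrivial}).
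\item We show that these operations can be alternated indefinitely without killing the class (\S\ref{sec:alg}).
\end{enumerate}
For a different construction of families from graphs which are not trivalent, in the case of disks, see \cite{BoW}.

Throughout, $n\ge4$, $m=n-1$, $S^1=\R/\Z$, and $X=S^1\times\R^m$ has coordinates $(\theta,y)$. We put
$\cB=B\Diff_c(X)\simeq B\Diff_\partial(S^1\times D^{n-1})$.

\section{Planar graphs}\label{sec:graph}

\subsection{Graphs and weights}

\begin{Def}
A \emph{graph} is a finite connected graph embedded in the oriented sphere, up to isotopy, with faces numbered $1,\dots,N$, where $N\ge3$, and with all vertices at least bivalent. Loops and multiple edges are allowed. Suppressing the bivalent vertices gives the \emph{core}. The \emph{type} is the list of the numbers of bivalent vertices on the subdivided edges of the core. A graph is \emph{admissible} if its type is $\emptyset$, $(1)$, $(2)$, $(1,1)$ or $(2,1)$.\qed
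\end{Def}

Graphs have no nontrivial automorphisms. Their vertex and edge sets satisfy $|\mathsf E|-|\mathsf V|=N-2$. An admissible graph has at most $3N-3$ edges, and remains admissible when a non-loop edge is contracted.

A \emph{weight} is a vector $a\in\Z^N$ with $a_2,\dots,a_N>0$, $a_N=1$ and $\sum a_i=0$. Let $\partial_i$ be the oriented boundary of the $i$-th face of $G$. We regard $a$ as the class in $H^1(G;\Z)$ with $a(\partial_i)=a_i$. One side of a simple cycle does not contain face $1$, so
\begin{equation}\label{eq:generic}
a\text{ takes a nonzero integer value on every simple cycle.}
\end{equation}

Let $\cT(G)$ be the manifold of pairs $(\theta,\lambda)$, where $\theta\in(S^1)^{\mathsf V}$ and $\lambda$ is a real 1-cochain representing $a$ such that $\lambda_e\equiv\theta_{v'}-\theta_v$ mod $1$ for each edge $e\colon v\to v'$. An integral cochain $\alpha$ representing $a$ identifies $\cT(G)$ with $\R^{\mathsf V}/\Z$, by $\lambda_e=\theta_{v'}+\alpha_e-\theta_v$. For a non-loop edge $e$ we have $\cT(G/e)=\{\lambda_e=0\}\subset\cT(G)$, and both spaces have the homotopy type of $S^1$. Let $\Omega(G)$ denote the differential forms on $\cT(G)$ that are invariant under the simultaneous rotation of all $\theta_v$.

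\subsection{Orientations and a graph cocycle}

For $\beta\in\Omega(G)$ we think of $(G,\beta)$ as the formal expression
\[ \prod_{v\in\mathsf V}\int_v\ \prod_{e\in\mathsf E}P_e\wedge\beta , \]
where $\int_v$ has degree $-n$, $P_e$ has degree $n-1$, and reversing $e$ multiplies $P_e$ by $(-1)^n$. An \emph{orientation} of $G$ is a choice of order of the factors and of edge directions, modulo the resulting signs. The signs in all the operators below are given by the Koszul rule for this expression.

\begin{Def}
Let $\cC^+(a)$ be the direct sum of the spaces $\Omega(G)$ over admissible graphs with $N$ faces, where reversing the orientation of $G$ changes the sign. Set $\deg(G,\beta)=2(N-2)-|\mathsf V|+\deg\beta$ and
\[ d(G,\beta)=\pm(G,d\beta)+\sum_{e\text{ not a loop}}\pm(G/e,\beta|_{\lambda_e=0}), \]
with the signs of Stokes' formula. Let $\cC(a)$ be the subcomplex of graphs of type $\emptyset$.\qed
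\end{Def}

\begin{Lem}\label{lem:one}
$H^0(\cC(a))$ is spanned by a cocycle $\one=\sum\pm(G,1)$, the sum being over all trivalent graphs.
\end{Lem}

\begin{proof}
A cocycle of degree zero is a combination of trivalent graphs with constant coefficients. For even $n$, an orientation amounts to an order of the edges. For odd $n$ it amounts to an order of the edges together with an orientation of $H_1(G;\R)$ \cite{CV}. The basis $\partial_1,\dots,\partial_{N-1}$ provides the latter, compatibly with contraction. In both cases the cocycles are therefore the top dimensional cellular Borel--Moore cycles of the space of metric graphs of type $\emptyset$. By Strebel's theorem \cite[Theorem 2.1]{K1} this space is $\mathcal M_{0,N}\times\R_{>0}^N$, which is a connected oriented manifold.
\end{proof}

\subsection{Three operators}

\subsubsection{Rotation} Let $\sR$ be the contraction of $\beta$ with $\sum_v\partial/\partial\theta_v$. It has degree $-1$ and anticommutes with $d$.

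\subsubsection{Angles} Fix $i$ with $1<i<N$. Let $w\in H^1(G;\Z)$ take the value $-1$ on $\partial_1$, the value $1$ on $\partial_N$, and $0$ on the other faces. An \emph{anchor} $p=(o,\pi)$ is a corner $o$ of face $N$ with an edge path $\pi$ from $o$ to a specified corner of face $i$. Write $\theta_p$ for the value of $\theta$ at $o$. Given a second anchor $p'=(o',\pi')$, take a path $\rho$ along $\partial_N$ from $o$ to $o'$, and a path $\rho'$ along $\partial_i$ from the end of $\pi$ to the end of $\pi'$. Put
\begin{equation}\label{eq:t}
t(p,p')=\lambda(\rho)-w(\rho\,\pi'\rho'^{-1}\pi^{-1}).
\end{equation}
This is independent of $\rho,\rho'$, because $a_N=w(\partial_N)=1$ and $w(\partial_i)=0$. It is a rotation invariant function on $\cT(G)$, is compatible with contraction, and satisfies
\[ t(p,p')+t(p',p'')=t(p,p''),\qquad dt(p,p')=d\theta_{p'}-d\theta_p . \]
We may thus introduce formal functions $\varphi_p$ with $\varphi_{p'}-\varphi_p=t(p,p')$ and $d\varphi_p=d\theta_p$. Choose an anchor $p_G$ for each $G$, let $\varphi$ multiply $\Omega(G)$ by $\varphi_{p_G}$, and put $x_i=d\varphi-\varphi d$. The formal functions drop out:
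\begin{equation}\label{eq:x}
x_i(G,\beta)=\pm(G,d\theta_{p_G}\wedge\beta)+\sum_e\pm\bigl(G/e,\ t(p_{G/e},p_G/e)\,\beta|_{\lambda_e=0}\bigr).
\end{equation}
The operator $x_i$ has degree $1$, preserves $\cC(a)$ and anticommutes with $d$. A change of anchors changes it by the commutator of $d$ with multiplication by honest functions, so its action on cohomology is well defined.

\subsubsection{Deletion of an edge} For a weight $a\in\Z^N$ put
\[ a^+=(3a_1,\dots,3a_{N-1},2,1)\in\Z^{N+1}. \]
Let $G$ be a graph of type $\emptyset$ with weight $a^+$. Suppose that $e\colon v\to v'$ separates faces $N$ and $N+1$, and is directed along $\partial_{N+1}$. Give $G\setminus e$ the weight $a$, with the merged face numbered $N$. Define $\mu_e\colon\cT(G\setminus e)\to\cT(G)$ by multiplying all coordinates by $3$ and setting
\begin{equation}\label{eq:lambda}
\lambda_e=1-3\lambda(\partial_{N+1}-e).
\end{equation}
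Fix an even function $\varrho$ of integral one supported in $(-\frac12,\frac12)$, and put $\chi_e=d\theta_v\wedge\varrho(\lambda_e)\,d\lambda_e\in\Omega^2(G\setminus e)$. This form vanishes if $e$ is a loop, since $\lambda_e$ is then a nonzero integer. Define
\[ \sS\colon\cC(a^+)\to\cC^+(a),\qquad \sS(G,\beta)=\sum_e\pm(G\setminus e,\ \chi_e\wedge\mu_e^*\beta). \]
For the sign, substitute $\sigma\wedge\chi_e$ for $P_e$, where $\sigma$ is a symbol of degree $n-3$, then move $\sigma$ to the front and drop it. The form $\chi_e$ is closed, and $\chi_e,\mu_e$ are compatible with the contraction of any other edge. Hence $\sS$ is, up to sign, a cochain map of degree zero.

The following proposition will be proved in \S\ref{sec:alg}.

\begin{Prop}\label{prop:alg}
The following hold on cohomology.
\begin{enumerate}
\item $\sR\one=0$ and $\sR x_i+x_i\sR=\mathrm{id}$.
\item $\sS x_i=\pm x_i\sS$ for $1<i<N$, and $\sS x_N=0$.
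\item $\sS\one=c_0\one$ in $H^0(\cC^+(a))$, with $c_0\ne0$.
\end{enumerate}
\end{Prop}

\begin{Rem}
It may help to think of $\cC(a)$ as the cochains of the pure braid group on $N-1$ strands. Then $\sS$ is dual to adding a strand, $\sR$ is dual to multiplication by the full twist, and $x_i$ is the winding number of strands $1$ and $i$. We will not use this interpretation.\qed
\end{Rem}

\section{Cohomology classes of $\cB$ from configuration space integral}\label{sec:int}

Fix $k\ge1$ and put $M=3k+3$. From now on $N\le k+2$, so admissible graphs have at most $M$ edges.

\subsection{Propagators}

An \emph{$X$-bundle of radius $r\ge1$} is a smooth bundle $E\to B$ over a compact manifold, whose structure group consists of diffeomorphisms of $X$ supported in $\{|y|<r\}$. A \emph{coordinate} is a smooth map $f=(\theta,y)\colon E\to X$ which is the projection on the product part $|y|\ge r$, and has $|y|\le r$ elsewhere. Coordinates exist and are unique up to homotopy, because $H^q(S^1\times D^m,\partial;\Z)=0$ for $q\le2$.

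Let $\tilde E$ be the infinite cyclic cover on which $\theta$ is real valued, with deck transformation $\tau$. For open $U\subset E$ put $U^{[2]}=(\tilde U\times_B\tilde U)/\langle\tau\times\tau\rangle$. We write $\Delta\theta,\Delta y$ for the differences of the coordinates of the two points, and $\Bl$ for the real oriented blow-up along the diagonal.

Take lines $\ell_1,\dots,\ell_M\subset\R^m$ through $0$ and a number $0<\epsilon<1/M$; these will be specified in \S\ref{ss:generic}. Take a top degree form on $S^{n-1}$ of integral one, concentrated near $(0\times\ell_j)\cap S^{n-1}$, on which the antipodal map acts by $(-1)^n$. Pull it back along the map sending $(\theta,y)\in\R^n\setminus0$ to the direction of $(\theta,y/\sqrt{1+|y|^2})$. This gives a closed form $\omega_j$, smooth on the blow-up of the origin. We arrange that on its support $|\theta|\le\epsilon$ and $y$ makes an angle at most $\epsilon$ with $\ell_j$.

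\begin{Def}
A \emph{model} is a collection of forms $\omega_j(\kappa\Delta\theta,\ \Delta y+s)$, $1\le j\le M$. Here $\kappa\ge1$ is a function on $B$, and $s$ is a smooth $\R^m$-valued function of $(b,\theta,\theta')\in B\times\R^2/\Z$, antisymmetric in $\theta,\theta'$, with $|s|\le1$ where $\kappa|\Delta\theta|\le1$. \emph{Propagators} for a coordinate and a model are closed $(n-1)$-forms $P_1,\dots,P_M$ on $\Bl E^{[2]}$ with two properties. The exchange of the two points acts on them by $(-1)^n$, and they agree with the model outside a compact subset of $U^{[2]}$, where $U=\{|y|<r+1\}$.\qed
\end{Def}

Let $W\to B$ be a bundle of open oriented $n$-manifolds, and let $Y$ be $W\times_BW$ or $W^{[2]}$. The obstruction to extending a closed $(n-1)$-form, given outside a compact subset of $\Bl Y$, is the middle term of the exact sequence
\begin{equation}\label{eq:obs}
H^n_c(Y)\longrightarrow H^n_c(\Bl Y)\longrightarrow H^1_c(W)
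\end{equation}
which comes from the Thom isomorphism. For $W=U$ and $Y=U^{[2]}$ the fibers are $S^1\times\R^{n-1}$ and $S^1\times\R^{2n-1}$, so both outer groups vanish. After symmetrizing, we see that propagators exist.

Any model can be deformed to the one with $s=0$, $\kappa=1$. The same argument over $B\times[0,1]$, relative to the ends, therefore connects any two choices of coordinate, model and propagators. Finally, $P_j$ has integral one on each fiber of the sphere bundle over the diagonal, since this integral is locally constant and equals one far away.

\subsection{General position}\label{ss:generic}

We first fix a family of closed 3-braids for use in \S\ref{sec:nontrivial}. Let $\Sigma=S^{n-3}$. We want $g\colon\Sigma\times S^1\to\R^m$ with $|g_c(\theta-\frac13)-g_c(\theta)|\ge3$ everywhere, such that the Gauss map
\begin{equation}\label{eq:gauss}
\Sigma\times S^1\to S^{m-1},\qquad(c,\theta)\mapsto\text{direction of }g_c(\theta-\tfrac13)-g_c(\theta)
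\end{equation}
has degree $\pm1$. Start with a parametrized circle which is stationary on a short interval $J$ and on $J\pm\frac13$. On $\Sigma\times J$, let the point sweep out an $(m-1)$-sphere which encloses the point at $J-\frac13$ but not the point at $J+\frac13$. Then rescale. The associated closed braids are $\{(3\theta,g_c(\theta))\}\subset X$.

A \emph{linear tree} is a tree with at least one inner vertex and with edges numbered by distinct elements of $\{1,\dots,M\}$, together with a map of its vertices to $\R^m$ such that the vector of edge $j$ lies in $\ell_j$.

\begin{Lem}\label{lem:lines}
For generic $\ell_1,\dots,\ell_M$, none of the following exists.
\begin{enumerate}
\item[(a)] A linear tree with its leaves at $0$ and its inner vertices away from $0$, having at most three bivalent vertices, and at most two if it is a path.
\item[(b)] A linear tree without bivalent vertices which, for some $(c,\theta)$, has its leaves in the set $\{g_c(\theta),g_c(\theta\pm\frac13)\}$ and its inner vertices outside this set.
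\item[(c)] Parameters $c,\theta,\theta'$ and $j\ne j'$ with $g_c(\theta-\frac13)-g_c(\theta)\in\ell_j$ and $g_c(\theta'-\frac13)-g_c(\theta')\in\ell_{j'}$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (a) and (b) contract the edges of length zero. They join inner vertices, and the hypotheses persist. Let there be $p$ inner vertices and $l$ leaves. The lines of the $p+l-1$ edges range over a manifold of dimension $(m-1)(p+l-1)$. By Sard's theorem it is enough that the configurations have smaller dimension.

In (a), modulo scaling, they have dimension $mp-1$, so we need $p\le(m-1)(l-1)$. This holds because $m\ge3$, $p\le2$ if $l=2$, and $p\le l+1$ if $l\ge3$. In (b) they have dimension $mp+m-1$, so we need $p<(m-1)(l-2)$. This holds because $1\le p\le l-2$. In (c) the required inequality is $m<2(m-1)$.
\end{proof}

Fix such lines. Let $G$ be admissible, and let $\alpha$ be an integral cochain representing its weight. Let $\tilde E^{\mathsf V}$ be the fiber product over $B$. An edge $e\colon v\to v'$ gives a map
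\[ \tilde E^{\mathsf V}/\Z\to E^{[2]},\qquad x\mapsto(x_v,\tau^{\alpha_e}x_{v'}). \]
Up to canonical isomorphism this is independent of $\alpha$. By \eqref{eq:generic}, the edges sent to the diagonal at any one point form a forest, so the corresponding diagonals meet transversally. Blowing them up gives a bundle $C_G(E)\to B$ of manifolds with corners. \emph{Its fiberwise boundary faces correspond to the non-loop edges $e$, and are $S^{n-1}$-bundles over $C_{G/e}(E)$.} The coordinate gives a map $\theta\colon C_G(E)\to\cT(G)$.

For an injection $j\colon\mathsf E\to\{1,\dots,M\}$, let $P_{G,j}$ be the product over all edges $e$ of the pull-backs of $P_{j(e)}$.

\begin{Lem}\label{lem:support}
There is a constant $r_0$ such that, if $\epsilon$ is small enough, all the forms $P_{G,j}$ on all bundles of radius $r$ are supported where $|y_v|\le r_0r$ for every $v$. In particular they have compact support.
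\end{Lem}

\begin{proof}
Otherwise there is a sequence of examples with $\epsilon\to0$ and $\rho/r\to\infty$, where $\rho=\max|y_v|$. We may assume that $G$ and $j$ are fixed and that $y_v/\rho\to z_v$. An edge $e\colon v\to v'$ with an end whose limit is nonzero eventually carries the model form. So $|\lambda_e|\le\epsilon$ and $z_{v'}-z_v\in\ell_{j(e)}$. Since $M\epsilon<1$, \eqref{eq:generic} shows that the vertices with $z_v\ne0$ span a forest. One of its components, with the other incident edges as legs, is a tree excluded by Lemma \ref{lem:lines}(a).

Compactness follows because $G$ is connected and $\Delta\theta$ is bounded on the support of each $P_j$.
\end{proof}

We fix $\epsilon$ so small that this lemma and Step 1 in \S\ref{ss:sat} apply. Neither requirement depends on the bundle or on the weight.

\subsection{Configuration space integral}

Define $I(G,\beta)\in\Omega^*(B)$ to be the average, over all injections $j$, of the fiber integrals
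\[ \int_{C_G(E)/B}P_{G,j}\wedge\theta^*\beta . \]
Its degree is $(n-1)|\mathsf E|-n|\mathsf V|+\deg\beta=(N-2)(n-3)+\deg(G,\beta)$.

\begin{Thm}\label{thm:Z}
The integral $I$ induces linear maps
\[ Z\colon H^\delta(\cC^+(a))\to H^{(N-2)(n-3)+\delta}(\cB;\R) \]
with the following properties.
\begin{enumerate}
\item For each $\xi\in\pi_*\cB$ there are only finitely many weights $a$ for which $\pair{Z(\gamma)}{\xi}$ can be nonzero.
\item $Z(\gamma)$ vanishes on the image of $\pi_*B\Diff_\partial(D^n)$, for a disk $D^n\subset X$.
\end{enumerate}
\end{Thm}

\begin{proof}
By Lemma \ref{lem:support}, Stokes' formula applies. On the face of an edge $e$, the form $P_{j(e)}$ integrates to one over the spheres, and all other factors come from $C_{G/e}(E)$. Thus $I$ is a cochain map. Applying it over $B\times[0,1]$ shows that the induced map on cohomology is independent of coordinate, model and propagators. It is natural in $B$, and every finite complex is homotopy equivalent to a compact manifold, so we obtain classes on $\cB$.

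For (1), choose propagators for $\xi$. They do not depend on $a$, and are supported where $|\Delta\theta|\le\Lambda$ for some $\Lambda$. The integrand vanishes if $|a_1|>2M\Lambda$.

For (2), take the disk convex and so small that $\theta$ varies by less than $\epsilon$ on a slightly larger open disk. Let $W$ be the subbundle given by the latter, and choose a coordinate mapping $W$ into that disk. By \eqref{eq:obs} we may take propagators which differ from the model only on $W\times_BW$. Then $|\lambda_e|\le\epsilon$ for every edge on the support of $P_{G,j}$. By \eqref{eq:generic} this support is empty.
\end{proof}

\section{Non-triviality of $Z$}\label{sec:nontrivial}

\subsection{Main evaluation}

\begin{Thm}\label{thm:nontrivial}
Let $0\le\delta\le k$ and let $t\ge2$ be an integer. There are a weight $a\in\Z^{k+2}$ with $a_1=-3^{k-1}(t+1)$, a class $\gamma\in H^\delta(\cC(a))$, and $\xi\in\pi_{k(n-3)+\delta}\cB$, such that $\pair{Z(\gamma)}{\xi}\ne0$.
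\end{Thm}

We deduce this from two propositions, proved in the following subsections.

\begin{Prop}\label{prop:ops}
For $\xi\in\pi_q\cB$, $q\ge1$, there are $\xi^{\rm rot}\in\pi_{q+1}\cB$ and $\xi^{\rm sat}\in\pi_{q+n-3}\cB$ such that
\[ \pair{Z(\gamma)}{\xi^{\rm rot}}=\pm\pair{Z(\sR\gamma)}{\xi},\qquad \pair{Z(\gamma')}{\xi^{\rm sat}}=\pm\pair{Z(\sS\gamma')}{\xi} \]
for all cocycles $\gamma\in\cC(a)$ and $\gamma'\in\cC(a^+)$.
\end{Prop}

\begin{Prop}\label{prop:theta}
For $a=(-t-1,t,1)$ with $t\ge2$, there is $\xi_0\in\pi_{n-3}\cB$ with $\pair{Z(\one)}{\xi_0}\ne0$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:nontrivial}]
Choose $u_1,\dots,u_k\in\{0,1\}$ with sum $\delta$. Let $\xi_1$ be $\xi_0$ or $\xi_0^{\rm rot}$, according as $u_1$ is $0$ or $1$. For $s\ge2$ let $\xi_s$ be $\xi_{s-1}^{\rm sat}$ or $(\xi_{s-1}^{\rm sat})^{\rm rot}$, according as $u_s$ is $0$ or $1$. For the weight obtained from $(-t-1,t,1)$ by applying $a\mapsto a^+$ a total of $s-1$ times, put
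\[ \gamma_s=x_{s+1}^{u_s}\cdots x_3^{u_2}x_2^{u_1}\one . \]
By Proposition \ref{prop:alg}(1), $\sR^{u_1}\gamma_1=\one$. For $s\ge2$ write $\gamma_s=x_{s+1}^{u_s}\gamma'$. Since $\sS x_{s+1}=0$, Proposition \ref{prop:alg} gives
\[ \sS\sR^{u_s}\gamma_s=\sS\gamma'=\pm c_0\gamma_{s-1} \]
in the cohomology of $\cC^+$. Propositions \ref{prop:ops} and \ref{prop:theta} now give $\pair{Z(\gamma_s)}{\xi_s}\ne0$ by induction on $s$. Take $s=k$.
\end{proof}

\subsection{Rotation and satellite}\label{ss:sat}

We prove Proposition \ref{prop:ops}. Both operations first produce a map $F\colon S^p\times S^q\to\cB$, $p\ge1$, which is nullhomotopic on $S^p\times*$. The class $F_*[S^p\times S^q]$ is then spherical. Indeed, stacking in the $\R^m$-direction makes $\cB$ a connected homotopy associative $H$-space. So $F\simeq F'\cdot(F|_{*\times S^q}\circ\mathrm{pr}_2)$, where $F'$ factors through $S^p\wedge S^q$. The two maps $F,F'$ agree on the fundamental class, because $F'_*[S^p]=0$. It therefore suffices to evaluate $Z$ on $F$.

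Represent $\xi$ by a bundle $E\to S^q$ of radius $1$, with coordinate $f=(\theta,y)$.

For $\xi^{\rm rot}$ take $S^1\times E$, with its trivialization at infinity rotated by $c\in S^1$. Use the coordinate $(\theta+c,y)$ and the propagators of $E$ for the model $s=0$, $\kappa=1$. Then only $\theta^*\beta$ depends on $c$, and integration over $c$ replaces $\beta$ by its contraction with $\sum\partial/\partial\theta_v$. This proves the first formula.

For $\xi^{\rm sat}$ take a large number $L$ and the embeddings
\[ \iota_c(\theta,y)=(3\theta,\ Lg_c(\theta)+y),\qquad |y|<L,\quad c\in\Sigma . \]
Replace the image of $\iota_c$ by the part $|y|<L$ of $E$, which we call the \emph{tube}. This gives an $X$-bundle $E'\to\Sigma\times S^q$ of radius $O(L)$. Its coordinate is $\iota_c\circ f$ on the tube and the identity elsewhere. The preimage of the tube in $\tilde E'$ has three components, called \emph{strands}.

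On $E'$ use the model with $\kappa=L^2$ and $s=0$. On pairs of points in the same strand it restricts to
\[ \omega_j\bigl(3L^2\Delta\theta,\ \Delta y+L(g_c(\theta')-g_c(\theta))\bigr), \]
which for large $L$ is a model for $\Sigma\times E$. Choose propagators $P_j$ on $\Sigma\times E$ for this model. Define propagators on $E'$ to be $P_j$ on pairs in the same strand, and the model on all other pairs. Let $G$ be a graph of type $\emptyset$ with weight $a^+$. Call an edge of a configuration \emph{crossing} if its lifted ends lie in different strands.

\smallskip\noindent
\emph{Step 1. If $\epsilon$ is small and $L$ is large, then on the support of $P_{G,j}$ all vertices lie in the tube and at most one edge is crossing.}

Take a sequence of counterexamples with $\epsilon\to0$ and $L\to\infty$, and divide the $y$-coordinates by $L$. By Lemma \ref{lem:support} they stay bounded, so we may pass to a limit, in which $c$ also converges. An edge with an end whose limit is off the braid carries the model form. So in the limit it has $\lambda_e=0$ and is parallel to $\ell_{j(e)}$. By \eqref{eq:generic}, such vertices span a forest. Each component lies in one slice $\{\theta\}\times\R^m$, and with its legs is a tree excluded by Lemma \ref{lem:lines}(b). Hence all vertices converge to the braid, and eventually lie in the tube. Crossing edges also carry the model form, and two of them would contradict Lemma \ref{lem:lines}(c).

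\smallskip\noindent
\emph{Step 2. Reduction to integrals on $E$.}

A face with no crossing edge on its boundary has weight divisible by $3$. Faces $N$ and $N+1$ have weights $2$ and $1$. So there is exactly one crossing edge $e\colon v\to v'$, and it separates these two faces. It is not a loop, because $|\lambda_e|\le\epsilon$.

The configurations in the tube whose only crossing edge is $e$ are precisely the configurations of $G\setminus e$ in the part $|y|<L$ of $\Sigma\times E$, with weight $a$. Under this identification the map to $\cT(G)$ is $\mu_e\circ\theta$. Direct $e$ along $\partial_{N+1}$. By \eqref{eq:lambda}, $\theta_{v'}=\theta_v+(\lambda_e-1)/3$. So the form on $e$ is the pull-back, by $(\theta,\lambda,y,y')=(\theta_v,\lambda_e,y_v,y_{v'})$, of
\[ \chi'_j=\omega_j\Bigl(L^2\lambda,\ L\bigl(g_c(\theta+\tfrac{\lambda-1}3)-g_c(\theta)\bigr)+y'-y\Bigr). \]
By Lemma \ref{lem:support} for $G\setminus e$, only points with $|y_v|\le r_0$ contribute, and $r_0$ is independent of $L$. Take $L>r_0+1$, and let $D\subset\R^m$ be the disk of radius $r_0+1$. Then $\chi_j'$ is a smooth closed $(n-1)$-form on $\Sigma\times S^1\times(-\frac12,\frac12)\times D\times D$ with compact support in $\lambda$. For $\gamma'=\sum(G,\beta_G)$, the form $I(\gamma')$ is the average over $j$ of
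\begin{equation}\label{eq:J}
\sum_{G,e}\pm\int_{C_{G\setminus e}(\Sigma\times E)/\Sigma\times S^q}\chi'_{j(e)}\wedge P_{G\setminus e,j}\wedge\theta^*\mu_e^*\beta_G .
\end{equation}

\smallskip\noindent
\emph{Step 3. Normalization of $\chi_j'$.}

Insert into \eqref{eq:J} arbitrary closed forms $\chi'_j$ with compact support in $\lambda$. By Stokes' formula, the differential of the averaged sum is, up to sign, the same expression for $d\gamma'$: both are sums over the pairs of a deleted edge and a different, contracted edge. So the result is closed. This remains true with $\Sigma\times[0,1]$ in place of $\Sigma$. Hence the integral over $\Sigma\times S^q$ depends only on the cohomology classes of the $\chi_j'$.

The relevant cohomology group is $\R$, by integration over $\Sigma\times S^1\times(-\frac12,\frac12)$. The integral of $\chi'_j$ is the degree of \eqref{eq:gauss}, up to a sign independent of $j$. We may therefore replace every $\chi_j'$ by $\pm\sigma\wedge d\theta\wedge\varrho(\lambda)d\lambda$, where $\sigma$ is the unit volume form of $\Sigma$. The average of \eqref{eq:J} becomes $\pm\sigma\wedge I(\sS\gamma')$, computed on $\Sigma\times E$. By Theorem \ref{thm:Z} the class of $I(\sS\gamma')$ is pulled back from $S^q$. This proves the second formula.\qed

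\subsection{The theta cycle}

We prove Proposition \ref{prop:theta}. The cycle is that of \cite{W1,W2}, and the localization of the integral follows \cite{KT,L,W2}. We give the details because our propagators differ from theirs.

\subsubsection{Vertex bundles}
Let $(p_1,p_2,p_3)$ be $(1,1,n-2)$ or $(1,n-2,n-2)$. Put $d=p_1+p_2-2$, which is $0$ or $n-3$. Let $V$ be the boundary connected sum of the $S^{p_h}\times D^{n-p_h}$, with core spheres $K_h$. It is the complement in $D^n$ of tubular neighborhoods of three standard disks $D_1,D_2,D_3$, of which $D_3$ is an arc. Let $\eta_h$ be closed forms on $V$, dual to the $K_h$, pulled back from the spheres and with disjoint supports.

\begin{Lem}\label{lem:vertex}
There is a bundle $E_V\to S^d$ with trivialized boundary and with fiber $V$ over the base point, such that each fiber becomes $D^n$ when the three neighborhoods are glued back. The $\eta_h$ extend from the boundary and the base fiber to closed forms on $E_V$ with $\int_{E_V}\eta_1\eta_2\eta_3=\pm1$. If $n=4$ and $d=0$, we may also arrange that $\int\eta_3^2=0$ on both fibers.
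\end{Lem}

\begin{proof}
Let $V_{12}\simeq S^{p_1}\vee S^{p_2}$ be the complement of the neighborhoods of $D_1,D_2$. Represent the Whitehead product of the two spheres, an element of $\pi_d\Omega V_{12}$, by a family of arcs based at $D_3$. As $d+2<n$, we may take the arcs embedded. They can be framed relative to the ends and the base point, because the normal bundle is stably trivial of rank $n-1>d+1$. If $d>0$, subtract inside a small ball the image of this family in $D^n$, so that it becomes trivial as a family of framed arcs in $D^n$. Let $E_V$ be the complement of the moving tube.

Extend the standard $\eta_1,\eta_2$ by zero to forms $\zeta_1,\zeta_2$ on $V_{12}$. A Whitehead product is nullhomologous, so $\zeta_h=d\upsilon_h$ on the moving tube. Here $\upsilon_h$ is a form on $S^d\times V_{12}$ that vanishes near the boundary and the base fiber. Put $\eta_h=\zeta_h-d\upsilon_h$ for $h=1,2$.

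The obstruction to extending $\eta_3$ is Poincar\'e dual to a class in $H_{d+1}$ of a fiber, carried by the longitudes of the moving arc. By Alexander duality it is determined by the linking numbers of the family with $D_1$, with $D_2$, and, if $d>0$, with itself. The first two vanish because the Whitehead product is nullhomologous. The last vanishes by triviality in $D^n$.

Since $\zeta_1\zeta_2=0$, we have $\eta_1\eta_2=-d(\upsilon_1\zeta_2\pm\eta_1\upsilon_2)$. Stokes' formula gives $\int\eta_1\eta_2\eta_3=\pm\int_{S^d\times I}\upsilon_1\zeta_2$. This is Whitehead's integral for the Hopf invariant, and equals $\pm1$ on the Whitehead product.

Finally let $n=4$ and $d=0$. On the second fiber take a closed 2-form $\nu$ vanishing near the boundary, with $\int\nu\eta_3=1$. We have $\int\nu^2=0$, as this fiber lies in $D^4$. Adding a multiple of $\nu$ to $\eta_3$ makes $\int\eta_3^2=0$, and does not affect the previous computation.
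\end{proof}

\subsubsection{The cycle}
Embed a handlebody $V_1$ of the first kind in $X$, by restricting an embedding of $D^n$. Take small meridian spheres $K_h'$ of its cores $K_h$; they have dimensions $n-2,n-2,1$. Thicken and join them to form a handlebody $V_2$ of the second kind, disjoint from $V_1$. Let the joining tubes wind around $S^1$ so that, for suitable lifts to $\tilde X$,
\begin{equation}\label{eq:lk}
\mathrm{lk}(K_h,\tau^lK'_{h'})=\begin{cases}\pm1&\text{if }h=h'\text{ and }l=l_h,\\0&\text{otherwise,}\end{cases}
\qquad(l_1,l_2,l_3)=(0,1,t+1).
\end{equation}
The cores of two different lifts of the same $V_i$ are unlinked.

Replacing $V_1,V_2$ by the bundles of Lemma \ref{lem:vertex} gives a bundle $E$ over $B_1\times B_2=S^0\times S^{n-3}$. Replacing $V_1$ alone does not change $X$, up to compactly supported diffeomorphism, by the choice of its embedding. So $E$ consists of two $X$-bundles over $S^{n-3}$. We will show that the values of $Z(\one)$ on them differ by $\pm1$, which proves the proposition.

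\subsubsection{Adapted propagators}
Choose disjoint collared enlargements $V_i\subset V_i'\subset V_i''$. These are nullhomotopic in $X$, so the trivial bundle has a coordinate which is constant on each $V_i''$. It gives a coordinate on $E$ as well. Let $P^0_j$ be propagators for the trivial bundle with this coordinate.

On $V_i'$ the projection $\Pi\beta=\beta(*)+\sum_h(\int_{K_h}\beta)\eta_h$ is homotopic to the identity. By Hodge theory, $1-\Pi=dH+Hd$ for a continuous operator $H$. Take a cutoff $\psi$ supported in the interior of $V'_i$ and equal to one near $V_i$. Use $1-d\psi H-\psi Hd$ on each lift of each $V_i'$, and the identity elsewhere. This operator equals $\Pi$ near each lift of $V_i$. Substituting the extended forms $\eta_h$ there gives an equivariant cochain map $\Phi\colon\Omega^*(\tilde X)\to\Omega^*(\tilde E)$.

The form $(\Phi\otimes\Phi)P^0_j$ is defined and closed, except on pairs of points in the same lift of some $V_i'$. It agrees with the model outside a compact set, because $\Phi$ fixes forms that are constant functions on the lifts of $V_i''$. We extend it over $\Bl(W\times_{B_i}W)$, where $W\to B_i$ is the bundle corresponding to the interior of $V_i''$, using \eqref{eq:obs}.

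The compactly supported cohomology of a fiber of $W$ lies in degrees $2$, $n-1$ and $n$, and $\dim B_i$ is $0$ or $n-3$. So the obstruction vanishes for $n\ge5$. For $n=4$ it is detected on one fiber over each component of $B_i$. On a base fiber, $\Phi$ is homotopic to the identity, so the form differs from $P^0_j$ by an exact form, and cutting off the primitive gives an extension.

There remains the second fiber over $B_1$ when $n=4$. Choose an extension $Q$, not necessarily closed, such that $dQ$ comes from a compactly supported form on $W\times W$. The obstruction is the number $\int dQ\wedge(\eta_3\otimes\eta_3)$. By Stokes' formula it is an integral over the sphere bundle and the outer boundary. The terms involving the modified part of the fiber are multiples of $\int\eta_3^2=0$, for degree reasons. The other terms are the same as for the base fiber. Hence this obstruction vanishes too.

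After symmetrizing we obtain propagators $P_j$ on $E$. On pairs with neither point over $V_i''$, they do not depend on the parameter in $B_i$.

\subsubsection{Evaluation}
For $N=3$, the cocycle $\one$ consists of one theta graph and three dumbbells, each with two vertices. The part of the configuration space where neither vertex lies in $V_i''$ contributes zero to the integral over $B_1\times B_2$. This is by degree if $i=2$, and by cancellation between the two points of $S^0$ if $i=1$. So one vertex lies in $V_1''$ and the other in $V_2''$. Every edge then joins different lifts and carries $(\Phi\otimes\Phi)P_j^0$. The collars contribute zero for the same reason as before, leaving an integral over $E_{V_1}\times E_{V_2}$.

Here the form on an edge is $\sum\pm\mathrm{lk}\cdot\eta_h\otimes\eta_{h'}$, the coefficients being the linking numbers of the cores of the two lifts involved. In particular it vanishes on a loop, and the dumbbells contribute zero.

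The three edges of the theta graph, directed suitably from one vertex to the other, have $\alpha$-values $\{0,1,t+1\}$ up to a common translation. As $t\ge2$, this set is not a translate of its negative. By \eqref{eq:lk}, exactly one assignment of the vertices to $V_1,V_2$, and exactly one relative lift, gives a nonzero integrand. Its integral is the product of the two integrals $\int\eta_1\eta_2\eta_3$ up to sign, and is independent of $j$. By Lemma \ref{lem:vertex} it is $\pm1$.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:end}

Write $q=k(n-3)+\delta$, with $0\le\delta\le k$. Let $\gamma_t$, $t\ge2$, be the classes of Theorem \ref{thm:nontrivial}. By Theorem \ref{thm:Z}(1), the $Z(\gamma_t)$ define a homomorphism $\pi_q\cB\to\bigoplus_t\R$. Each of its components is nonzero, so its image has infinite rank.

The complement of the unknot is a solid torus, and the space $\Omega^{n-2}SO(2)$ of normal framings is contractible. So isotopy extension gives an exact sequence (compare \cite[\S1.4]{FM})
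\[ \pi_q\emb{n}{n-2}\longrightarrow\pi_q\cB\longrightarrow\pi_qB\Diff_\partial(D^n). \]
The second map is split by the inclusion of a disk into $X$. By Theorem \ref{thm:Z}(2), the image of $\pi_q\emb{n}{n-2}$ in $\bigoplus_t\R$ is thus the same as that of $\pi_q\cB$.

The statement for $\femb{n}{n-2}$ follows because the space of long immersions has finitely generated homotopy groups. The homology statement follows because the unknot component is an $H$-space, so that its rational Hurewicz map is injective \cite{MM}.\qed

\section{The complexes $\cC(a)$}\label{sec:alg}

It remains to prove Proposition \ref{prop:alg}. Part (1) is immediate. The cocycle $\one$ contains only 0-forms. In \eqref{eq:x} the functions $t$ are rotation invariant, and $d\theta_{p_G}$ takes the value $1$ on the rotation vector field.

\subsection{Angles and deletion}

We prove (2). Let $\mathcal D$ be the complex spanned by triples $(G,e,\chi_e\wedge\beta)$, where $G,e$ are as in the definition of $\sS$ and $\beta\in\Omega(G\setminus e)$. Its differential contracts the edges other than $e$. Then $\sS=\sS_2\sS_1$, where $\sS_1\colon\cC(a^+)\to\mathcal D$ sums over $e$, and $\sS_2$ forgets $e$.

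A choice of an anchor of $G$ for each pair $(G,e)$ defines an operator $x'$ on $\mathcal D$, by pulling back \eqref{eq:x} along $\mu_e$. If $i<N$, a choice of an anchor of $G\setminus e$ for each pair defines an operator $x''$. As before, on cohomology neither depends on the choices. Anchors depending only on $G$ show that $\sS_1x_i=\pm x'\sS_1$. Anchors depending only on $G\setminus e$ show that $\sS_2x''=x_i\sS_2$.

Now choose anchors whose path avoids $e$ and starts at the corner of face $N+1$ just before $e$, at the vertex $v$. The terms with $d\theta_p$ vanish, since $\chi_e$ is divisible by $d\theta_v$. The starting corner is preserved by contraction, so we may take $\rho$ constant in \eqref{eq:t}.

If $i<N$, these are also anchors of $G\setminus e$. Each $t$ is then the value of $-w$ on a cycle avoiding $e$, and the class $w$ of $G$ restricts to that of $G\setminus e$. So $x'=x''$. If $i=N$, take the constant path to the corner of face $N$ on the other side of $e$. Then every $t$ vanishes and $x'=0$. This proves (2).

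\subsection{Removing bivalent vertices}

\begin{Lem}\label{lem:bivalent}
A cocycle of $\cC^+(a)$ without terms of type $(2,1)$ is cohomologous to a cocycle of $\cC(a)$.
\end{Lem}

\begin{proof}
Let $Q_\vartheta$ be the span of the graphs of type $\vartheta$, with the part of $d$ that preserves the type. Contraction within a doubly subdivided edge gives a map of complexes $Q_{(2)}\to Q_{(1)}$. On a fixed core it is a signed sum of three restriction maps, each of which induces the identity of $H^*(S^1)$. So it is an isomorphism on cohomology there. Filtering by the number of edges of the core shows that $Q_{(2)}\to Q_{(1)}$ is a quasi-isomorphism.

In the same way, $Q_{(2,1)}$ maps quasi-isomorphically to the complex of graphs of type $(1,1)$ with one bivalent vertex distinguished. Forgetting the distinction is split surjective. Hence $Q_{(2,1)}\to Q_{(1,1)}$ is onto in cohomology.

The $(1,1)$-part of our cocycle is a cocycle of $Q_{(1,1)}$. We can therefore remove it by a coboundary, without creating terms of type $(2,1)$. The result lies in the subcomplex of types $\emptyset,(1),(2)$. The quotient of this subcomplex by $\cC(a)$ is the cone of $Q_{(2)}\to Q_{(1)}$, which is acyclic.
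\end{proof}

\subsection{The coefficient $c_0$}

Deleting an edge creates at most two bivalent vertices. So Lemmas \ref{lem:bivalent} and \ref{lem:one} show that $\sS\one$ is cohomologous to $c_0\one$ for some $c_0$. We compute $c_0$ by an iterated integral.

Fix a trivalent graph $G_0$ in which face $N$ is bounded by a loop. Fix a point of $\cT(G_0)$, viewed as a map $G_0\to S^1$ which is linear on edges. If $G$ has core $G_0$, sliding its bivalent vertices along the edges gives a map from a product of simplices $\Delta_G$ to $\cT(G)$. The barycentric coordinates of $\Delta_G$ are indexed by the edges of $G$, so an order of these edges orients it. Its facets are the $\Delta_{G/e}$, for $e$ in a subdivided edge of $G_0$, with the same incidence signs as in $d$.

In degree zero put $\varepsilon(G,\beta)=\pm\int_{\Delta_G}\beta$ if $G$ has core $G_0$, and $\varepsilon(G,\beta)=0$ otherwise. The trivalent graph $G_0$ is not a contraction of any other core. So by Stokes' formula, with suitable signs depending on $\dim\Delta_G$, the functional $\varepsilon$ vanishes on coboundaries. Also $\varepsilon(\one)=\pm1$.

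Exactly two terms of $\sS\one$ have core $G_0$. In both, $e$ joins two points of the loop and cuts face $N$ into a bigon and a triangle. They differ in which of these is numbered $N+1$. The loop has $\lambda=a_N=1$, so $\Delta_G=\{0\le s\le s'\le1\}$. By \eqref{eq:lambda}, $\lambda_e=1-3(s'-s)$ in the first case and $\lambda_e=1-3(1-s'+s)$ in the second. The integrals of $\chi_e$ are
\[ \pm\int\varrho(\lambda)\frac{2+\lambda}3\,d\lambda=\pm\frac23,\qquad\pm\int\varrho(\lambda)\frac{1-\lambda}3\,d\lambda=\pm\frac13 . \]
Their sum is nonzero, whatever the signs. Hence $c_0\ne0$, and Proposition \ref{prop:alg} is proved.\qed

\end{document}
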